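\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bA}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Hone}{\mathcal H^1}
\newcommand{\one}{\mathbf 1}

\title[Lavrentiev gap in the plane]{Lavrentiev gap for generalized Orlicz functions in the plane: necessary and sufficient conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the density of smooth functions in planar generalized Orlicz--Sobolev spaces, with no assumption on the geometry or the continuity of the coefficients. Saddle points of checkerboard type are the only obstruction, and it is enough to test the Lavrentiev gap with affine boundary values on discs. For periodic weights, smooth functions of the harmonic coordinates are always dense, and $H=W$ is equivalent to the Keller--Dykhne identity.
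\end{abstract}
\maketitle

\section{Introduction}

Energies $\int_\Omega\Phi(x,|\nabla u|)\,dx$ whose growth changes from point to point have been studied intensively since the work of Zhikov~\cite{Zhi86}. The standard models are the variable exponent $t^{p(x)}$, the double phase potential $t^p+a(x)t^q$ with its logarithmic versions, and the weighted energy $w(x)t^p$, see the books~\cite{DHHR,HH}. In each of them the closure $H$ of smooth functions may be smaller than the energy space $W$. This leads to the Lavrentiev gap and to different notions of solution. A basic problem of the theory is to decide for which integrands $H=W$.

Many sufficient conditions are known. The classical one is the $\log$-H\"older continuity of the exponent~\cite{Zhi95}. For the double phase potential in $\R^d$ with $a\in C^{0,\alpha}$, Bul\'\i\v cek, Gwiazda and Skrzeczkowski~\cite{BGS} proved density for $q\le p+\alpha\max\{1,\frac pd\}$, and H\"ast\"o and Ok~\cite{HO} recently reached the optimal range $q\le p+\alpha\max\{1,\frac{p-1}{d-1}\}$. Conditions of Muckenhoupt type admit some discontinuous coefficients, see~\cite{ADKO,CCR}. Such conditions may be optimal for a class of integrands, but they are not necessary for an individual one. Two phases $t^p$ and $t^q$ separated by a straight line violate all of them, and yet $H=W$.

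The negative results start with Zhikov's checkerboard~\cite{Zhi86}, see also~\cite{Zhi95,Zhi98,ELM} and the fractal constructions of Balci, Diening and Surnachev~\cite{BDS}. Their common mechanism is a function of finite energy and a solenoidal field of finite conjugate energy which cross each other on a null set. Balci and Surnachev~\cite{BS} showed that for the checkerboard geometry this construction is exhaustive. If $a$ is the indicator of $\{|x_1|<|x_2|\}\subset\R^2$, and $\psi$ grows faster than $\phi$, then $H\ne W$ for $\phi(t)+a(x)\psi(t)$ exactly when both $\int_0\phi(1/r)\,r\,dr$ and $\int_0\psi^*(1/r)\,r\,dr$ converge. To our knowledge no criterion was available for general geometry.

In the present paper we obtain such a criterion in the plane. The integrand is only measurable in $x$, so all the models above are covered with arbitrary coefficients. The main result is Theorem~\ref{thm:main}, which describes the equality $H=W$ in two ways. The first is the inequality
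\[
 \int_Q\Phi(x,|\nabla u|)\,dx+\int_Q\Phi^*(x,|\nabla v|)\,dx\ \ge\ st
\]
for all quadrilaterals $Q$, where $u$ changes by $s$ between two opposite sides and $v$ changes by $t$ between the other two. If it holds with some positive constant in front of $st$, then $H=W$ and it holds with constant one. Thus every failure of density in the plane comes from the checkerboard mechanism. This condition is a relative of Rajala's reciprocality condition for metric surfaces~\cite{Raj}. The second description is the absence of the gap
\begin{equation}\label{eq:E12}
 \E_1(B,\xi):=\inf_{\varphi\in W_0^{1,1}(B)}\int_B\Phi(x,|\xi+\nabla\varphi|)\,dx
 \ <\ \inf_{\varphi\in C_0^\infty(B)}\int_B\Phi(x,|\xi+\nabla\varphi|)\,dx=:\E_2(B,\xi)
\end{equation}
for $\xi\in\R^2$ and almost all small discs $B$. By the Hahn--Banach theorem, $H\neq W$ always gives a gap after a suitable linear term is added to the energy. Here there is no such term, and the boundary values are affine.

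Behind the criterion stands a density theorem which is true whether or not $H=W$ (Theorem~\ref{thm:density}): smooth functions of $x$ and of the minimizers of the problems $\E_1(B,\xi)$ approximate every compactly supported function of finite energy. Its proof rests on a pointwise bound of an arbitrary minimizer with smooth boundary values by the minimizers with affine ones (Proposition~\ref{prop:dom} and Corollary~\ref{cor:dom}). This is a counterpart, for measurable integrands, of Rad\'o's gradient bound under the three point condition, see~\cite[Chapter~12]{GT}. We combine it with two classical devices, Kolmogorov's chaining and Poincar\'e's balayage. The latter takes the place of mollification.

In the second part of the paper we consider the energy $\int w|\nabla u|^2dx$ with a periodic weight such that $w,1/w\in L^1$. Each of the spaces $H$, $W$ has its own homogenized matrix, see Zhikov and Pastukhova~\cite{ZP}. In Theorem~\ref{thm:weight} we prove that smooth functions are always dense after passing to harmonic coordinates. Consequently a single number decides the question: $H=W$ if and only if the identity of Keller~\cite{Kel} and Dykhne~\cite{Dyk},
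\[
 \det\bA_H(w)\,\det\bA_H(1/w)=1,
\]
holds for the homogenized matrices computed with smooth functions. Example~\ref{ex} shows that Theorem~\ref{thm:weight} has no analogue in dimension four. We do not treat dimension three.

\section{Energy and function spaces}

Let $\Omega\subset\R^2$ be a bounded domain. We write $B_r(z)$ for an open disc, $\lambda B$ for the concentric dilate of $B$, and $\nabla^\perp v=(\partial_2v,-\partial_1v)$.

Let $\Phi:\Omega\times[0,\infty)\to[0,\infty)$ be measurable in $x$ and convex in $t$, with $\Phi(x,0)=0$, and let $\Phi^*(x,s)=\sup_{t\ge0}(st-\Phi(x,t))$. Our standing assumptions are the following.
\begin{enumerate}
\item $\Phi$ and $\Phi^*$ are finite and satisfy the $\Delta_2$-condition: $\Phi(x,2t)\le c\,\Phi(x,t)$ and $\Phi^*(x,2t)\le c\,\Phi^*(x,t)$ for all $x,t$.
\item $\Phi(\cdot,1)$ and $\Phi^*(\cdot,1)$ belong to $L^1(\Omega)$.
\end{enumerate}
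Then $L^{\Phi(\cdot)}(\Omega)$ is reflexive, its dual is $L^{\Phi^*(\cdot)}(\Omega)$, and $L^\infty\subset L^{\Phi(\cdot)}\subset L^1$. Boundedness and convergence in norm are equivalent to those in modular, see~\cite{DHHR,HH}. We set
\[
 \F(u):=\int_\Omega\Phi(x,|\nabla u|)\,dx,\qquad W=W^{1,\Phi(\cdot)}(\Omega):=\{u\in W^{1,1}(\Omega):\F(u)<\infty\},
\]
with the norm $\|u\|_{L^1}+\|\nabla u\|_{L^{\Phi(\cdot)}}$. By $H$ we denote the closure of $C^\infty(\Omega)\cap W$ in $W$.

\begin{definition}
The integrand $\Phi$ is \emph{regular} in $\Omega$ if $H=W$.
\end{definition}

This is an interior property. The equality $H_0=W_0$ for zero boundary values requires in addition that compactly supported functions be dense in $W_0$. That is a question about $\partial\Omega$, which we do not consider.

For $\mathcal U\subset W$ let $X(\mathcal U)$ be the closure in $W$ of the linear space of functions
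\[
 G(x,u_1(x),\dots,u_N(x)),\qquad N\ge0,\quad u_j\in\mathcal U,\quad G\in C^\infty(\R^{2+N}),\quad \nabla G\in L^\infty .
\]

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] Let $Y$ be a closed subspace of $W$. If $u_n\in Y$, $u_n\to u$ in $L^1(\Omega)$ and $\sup_n\F(u_n)<\infty$, then $u\in Y$ and $\F(u)\le\liminf\F(u_n)$.
\item[(ii)] Let $Y=H$ or $Y=X(\mathcal U)$. If $f_j\in Y$ and $G$ is Lipschitz, then $G(x,f_1,\dots,f_N)\in Y$. In particular $Y$ is stable under maxima, minima and products of bounded functions, and $X(\mathcal U)\subset H$ if $\mathcal U\subset H$.
\item[(iii)] A function in $H$ with compact support in an open set $O\subset\Omega$ is a limit of functions from $C_0^\infty(O)$. If $H$ contains all bounded compactly supported functions of $W$, then $\Phi$ is regular. If $\Phi$ is regular in a neighbourhood of each point, it is regular in $\Omega$.
\end{enumerate}
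\end{lemma}

\begin{proof}
By reflexivity $\nabla u_n\rightharpoonup\nabla u$ in $L^{\Phi(\cdot)}$, and (i) follows from Mazur's lemma. For (ii) we mollify $G$, approximate $f_j$ by the functions which define $Y$, and apply (i).

In (iii) truncation reduces everything to bounded functions. Let $u\in H$ be bounded with compact support in $O$, and let $u_n\to u$ be smooth. Take $\eta\in C_0^\infty(O)$ and $S\in C_0^\infty(\R)$ with $\eta S(u)=u$, and apply (i) to $\eta S(u_n)$. The other two claims follow with a locally finite partition of unity, as in the Meyers--Serrin theorem.
\end{proof}

When dealing with minimizers we normalize $\Phi$ so that $\Phi(x,\cdot)\in C^2(0,\infty)$ and
\begin{equation}\label{eq:pq}
 (p-1)\Phi'(x,t)\le t\,\Phi''(x,t)\le(q-1)\Phi'(x,t),\qquad 1<p\le2\le q<\infty ,
\end{equation}
where primes are derivatives in $t$. This does not restrict the class of spaces. Indeed, the two $\Delta_2$-conditions give $p\Phi\le t\Phi'\le q\Phi$ for some such $p,q$. Applying twice the operation $\Phi\mapsto\int_0^t\Phi(x,s)\,ds/s$ we obtain an integrand with \eqref{eq:pq}, and both $\Phi$ and $\Phi^*$ change only by bounded factors.

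Under \eqref{eq:pq} we have for $0<\lambda\le1$, omitting $x$,
\begin{equation}\label{eq:elem}
\begin{gathered}
 \lambda^{q-1}\Phi'(t)\le\Phi'(\lambda t)\le\lambda^{p-1}\Phi'(t),\qquad \Phi^*(\lambda t)\le\lambda^{q'}\Phi^*(t),\\
 \Phi(t)+\Phi^*(\Phi'(t))=t\,\Phi'(t)\le q\,\Phi(t).
\end{gathered}
\end{equation}
Put $A(x,z)=\Phi'(x,|z|)z/|z|$ and $V(x,z)=(\Phi'(x,|z|)/|z|)^{1/2}z$. With $m=|z|+|z'|$ and constants depending only on $p,q$ there holds (see~\cite{DE})
\begin{equation}\label{eq:DE}
\begin{gathered}
 (A(z)-A(z'))\cdot(z-z')\sim|V(z)-V(z')|^2\sim\frac{\Phi'(m)}m|z-z'|^2,\\
 |A(z)-A(z')|\lesssim\frac{\Phi'(m)}m|z-z'| .
\end{gathered}
\end{equation}

\section{Planar integrands with arbitrary geometry}

\begin{definition}[Crosses and saddle points]
Let $Q\Subset\Omega$ be a Lipschitz Jordan domain whose boundary is divided into four consecutive closed arcs $I_1,\dots,I_4$. Let $u\in W^{1,\Phi(\cdot)}(Q)$, $v\in W^{1,\Phi^*(\cdot)}(Q)$ and $s,t>0$. We call $(Q,u,v)$ a \emph{cross} if
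\[
 u=0\text{ near }I_1,\qquad u=s\text{ near }I_3,\qquad v=0\text{ near }I_2,\qquad v=t\text{ near }I_4 .
\]
Its \emph{cost} is
\[
 \frac1{st}\int_Q\big(\Phi(x,|\nabla u|)+\Phi^*(x,|\nabla v|)\big)\,dx .
\]
A point of $\Omega$ is a \emph{saddle point} of $\Phi$ if each of its neighbourhoods contains crosses of arbitrarily small cost.
\end{definition}

In the checkerboard examples of~\cite{Zhi86,BS} the functions $u,v$ are homogeneous of degree zero and have finite energies. They form a cross with $s=t=1$ in every square $(-r,r)^2$, so the origin is a saddle point.

We call a family $\mathcal B$ of discs $B\Subset\Omega$ \emph{ample} if for every compact $K\subset\Omega$ there is $r_K>0$ such that, for each $z\in K$, we have $B_r(z)\in\mathcal B$ for almost all $r<r_K$.

\begin{theorem}[Criterion]\label{thm:main}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\Phi$ is regular in $\Omega$.
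\item[(b)] The cost of every cross is at least one.
\item[(c)] $\Phi$ has no saddle point in $\Omega$.
\end{enumerate}
If $\Phi$ satisfies \eqref{eq:pq}, they are also equivalent to
\begin{enumerate}
\item[(d)] $\E_1(B,\xi)=\E_2(B,\xi)$ for all $\xi\in\R^2$ and all discs $B$ of an ample family.
\end{enumerate}
\end{theorem}

Conditions (b) and (c) are symmetric in $\Phi$ and $\Phi^*$, in agreement with the duality lemma of~\cite{BS}.

From now on, until the proof of Theorem~\ref{thm:main}, we assume \eqref{eq:pq}. For a disc $B\Subset\Omega$ let $W_0(B)$ be the space of functions in $W$ which vanish outside $B$. For $g\in W$ let $T_Bg$ be the unique minimizer of $\F$ in $g+W_0(B)$. If $g$ is defined on $\R^2$, we put $T_Bg=g$ on all of $\R^2\setminus B$. We write
\[
 u_{B,\xi}:=T_B(\xi\cdot x).
\]

\begin{theorem}[Density]\label{thm:density}
Let $\Phi$ satisfy \eqref{eq:pq} and let $\mathcal B$ be an ample family. Then every compactly supported function in $W$ belongs to
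\[
 X:=X(\{u_{B,\xi}:B\in\mathcal B,\ \xi\in\R^2\}).
\]
\end{theorem}

We prepare the proofs by a series of lemmata. The Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
 \int_BA(x,\nabla T_Bg)\cdot\nabla\varphi\,dx=0\qquad\text{for all }\varphi\in W_0(B).
\end{equation}
Let $F=T_Bg_1-T_Bg_2$, and let $\varphi\in W^{1,1}$ vanish outside $B$. Subtracting the two equations and using the strict monotonicity of $A$, we get
\begin{equation}\label{eq:van}
 \nabla\varphi=\one_E\nabla F\ \text{ for some measurable set }E\quad\Longrightarrow\quad\varphi=0 .
\end{equation}
The choice $\varphi=\one_B(F-k)_+$ gives the comparison principle
\begin{equation}\label{eq:comp}
 \|T_Bg_1-T_Bg_2\|_{L^\infty(B)}\le\|g_1-g_2\|_{L^\infty(\partial B)} .
\end{equation}

Minimizers may be discontinuous, so we need some care with pointwise values. For a locally bounded function $F$ let $F_*(x)$ and $F^*(x)$ be its essential lower and upper limits at $x$. These functions are lower and upper semicontinuous, respectively, and $F_*\le F\le F^*$ almost everywhere. We say that $F$ is \emph{continuous at $x$} if $F_*(x)=F^*(x)$, and then $F(x)$ denotes this value. The first lemma is the usual argument for weakly monotone functions, cf.~\cite{Man}.

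\begin{lemma}\label{lem:cont}
If $g\in C^\infty(\R^2)$, then $h=T_Bg$ is continuous at $\Hone$-almost every point of $\R^2$.
\end{lemma}

\begin{proof}
Let $x\in\overline B$ and $D=B_\rho(x)$ with $\rho$ small. For almost all $\rho$ the trace of $h$ on $\partial D$ is absolutely continuous. Let $k$ be the larger of the numbers $\max_{\partial D}h$ and $\sup_{D\setminus B}g$. By \eqref{eq:van} we have $\one_D(h-k)_+=0$, and there is a similar lower bound. If $D\setminus B\neq\emptyset$, then $x\in\partial B$ and $h=g$ on an arc of $\partial D$. So in all cases
\[
 \operatorname*{ess\,osc}_Dh\le\int_{\partial D}|\nabla h|\,d\Hone+\operatorname*{osc}_Dg .
\]
Averaging over $\rho\in(r,2r)$ we obtain $h^*(x)-h_*(x)\le\limsup_{r\to0}r^{-1}\int_{B_{2r}(x)}|\nabla h|\,dy$. The right-hand side vanishes $\Hone$-almost everywhere, see~\cite[Section~2.4.3]{EG}.
\end{proof}

In the next four statements we fix a disc, which we may take to be $B=B_r(0)$, a function $g\in C_0^\infty(\R^2)$ and a number
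\[
 M>\|\nabla g\|_\infty+r\|\nabla^2g\|_\infty .
\]
With $e_\theta=(\cos\theta,\sin\theta)$ we denote
\[
 h=T_Bg,\qquad u_\theta=u_{B,Me_\theta},\qquad F_\theta=u_\theta-h .
\]

\begin{lemma}\label{lem:conn}
For all $\theta$ and $c$ the open subsets $\{(F_\theta)_*>c\}$ and $\{(F_\theta)^*<c\}$ of $\R^2$ are connected and unbounded.
\end{lemma}

\begin{proof}
By symmetry we consider only the first set, and we write $F=F_\theta$. Outside $B$ the function $F$ equals $L(x)=Me_\theta\cdot x-g(x)$, and $|\nabla L|>r\|\nabla^2g\|_\infty$.

The restriction of $L$ to $\R^2\setminus B$ has no local maximum. Indeed, such a point $x_0$ would lie on $\partial B$, with $\nabla L(x_0)=-|\nabla L(x_0)|\,x_0/r$. Then the second derivative of $L$ along $\partial B$ at $x_0$ would be at least $|\nabla L(x_0)|/r-\|\nabla^2g\|_\infty>0$. It follows that all components of $\{L>c\}\setminus\overline B$ are unbounded.

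Suppose that $C$ is a bounded component of $\{F_*>c\}$. By the above, $C\subset B$. Almost every line parallel to an axis misses the $\Hone$-null set of discontinuities of $F$. On almost every such line $F_*$ is locally absolutely continuous, and it equals $c$ at the endpoints of the intervals in which the line meets $C$. Hence $\varphi=\one_C(F_*-c)$ belongs to $W^{1,1}(\R^2)$ and $\nabla\varphi=\one_C\nabla F$. By \eqref{eq:van} we get $\varphi=0$, which is absurd.

So every component is unbounded. Outside a large disc our set coincides with a half-plane, and this part of it is connected. Therefore there is exactly one component.
\end{proof}

\begin{proposition}\label{prop:dom}
There is a set $Z$ with $\Hone(Z)=0$ such that $h$ and all $u_\theta$ are continuous at every point outside $Z$, and
\[
 |h(x)-h(y)|\le\max_\theta|u_\theta(x)-u_\theta(y)|\qquad\text{for all }x,y\in\R^2\setminus Z .
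\]
\end{proposition}

\begin{proof}
By \eqref{eq:comp},
\begin{equation}\label{eq:lip}
 \|u_\theta-u_{\theta'}\|_{L^\infty(B_R(0))}\le MR\,|\theta-\theta'|\qquad\text{for }R\ge r .
\end{equation}
So we can take for $Z$ the union of the discontinuity sets of $h$ and of $u_\theta$ with rational $\theta$. For $x\notin Z$ the function $\theta\mapsto F_\theta(x)$ is continuous.

Let $x,y\notin Z$. It suffices to find $\theta$ with $F_\theta(x)\le F_\theta(y)$, since this means $h(y)-h(x)\le u_\theta(y)-u_\theta(x)$, and $x,y$ can be interchanged. Suppose that $F_\theta(x)>F_\theta(y)$ for all $\theta$. Put $c_\theta=\frac12(F_\theta(x)+F_\theta(y))$ and
\[
 O_\theta^+=\{(F_\theta)_*>c_\theta\}\ni x,\qquad O_\theta^-=\{(F_\theta)^*<c_\theta\}\ni y .
\]
These sets are disjoint. Fix $R$ so large that $B_R(0)$ contains $\overline B$ and the support of $g$, and $MR>\max_\theta|c_\theta|$. Then $\pm Re_\theta\in O_\theta^\pm$. By Lemma~\ref{lem:conn} there are paths $\gamma^\pm:[0,1]\to O_\theta^\pm$ leading from $x$ to $Re_\theta$ and from $y$ to $-Re_\theta$. Let $\alpha(\theta)$ be the total increment of the argument of the nonzero vector $\gamma^+-\gamma^-$.

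This number does not depend on the paths. Two choices differ by a loop in $O_\theta^+\times O_\theta^-$, which is homotopic to a loop in the first factor followed by a loop in the second. A loop in $O_\theta^+$ has winding number zero about $y$, because it misses the unbounded connected set $O_\theta^-$. The same is true for a loop in $O_\theta^-$ and the point $x$. In particular $\alpha$ is $2\pi$-periodic.

By semicontinuity there is $\varepsilon>0$ with $(F_\theta)_*\ge c_\theta+\varepsilon$ on $\gamma^+$ and $(F_\theta)^*\le c_\theta-\varepsilon$ on $\gamma^-$. By \eqref{eq:lip} the same paths lie in $O_{\theta'}^\pm$ for $\theta'$ close to $\theta$, and so do the short circular arcs from $\pm Re_\theta$ to $\pm Re_{\theta'}$. Appending these arcs, we find $\alpha(\theta')=\alpha(\theta)+\theta'-\theta$. Hence $\alpha(\theta)-\theta$ is constant on $\R$, which contradicts the periodicity.
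\end{proof}

The maximum in Proposition~\ref{prop:dom} is taken over infinitely many functions. We show that their gradients have a common majorant of finite energy. Let $\Theta_n=\{2\pi k2^{-n}:0\le k\le2^n\}$ and $\Theta=\bigcup_n\Theta_n$.

\begin{lemma}\label{lem:max}
The function $\Gamma=\sup_{\theta\in\Theta}|\nabla u_\theta|$ satisfies $\int_\Omega\Phi(x,\Gamma)\,dx<\infty$.
\end{lemma}

\begin{proof}
Outside $B$ we have $\Gamma=M$. Fix $\theta,\theta'$ and put $\zeta=M(e_\theta-e_{\theta'})$,
\[
 m=|\nabla u_\theta|+|\nabla u_{\theta'}|,\qquad\sigma=|\nabla u_\theta-\nabla u_{\theta'}|\le m,\qquad I=\int_B\frac{\Phi'(x,m)}m\,\sigma^2\,dx .
\]
We test the equations for $u_\theta$ and $u_{\theta'}$ with $u_\theta-u_{\theta'}-\zeta\cdot x$. By \eqref{eq:DE},
\[
 I\le c_0|\zeta|\int_B\frac{\Phi'(x,m)}m\,\sigma\,dx .
\]
The set $\{\sigma>2c_0|\zeta|\}$ contributes at most $I/2$ to the right-hand side. On the remaining set we use
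\[
 \frac{\Phi'(x,m)}m\,\sigma\le\Phi'(x,1+m)\max\{\sigma,\sigma^{p-1}\} .
\]
This is obvious for $m\ge1$. For $m<1$ it follows from $\Phi'(x,m)\le m^{p-1}\Phi'(x,1)$ and $m^{p-2}\le\sigma^{p-2}$. The integral of $\Phi'(x,1+m)\le q\,\Phi(x,1+m)$ is bounded uniformly in $\theta,\theta'$, because $\F(u_\theta)\le\int_\Omega\Phi(x,M)\,dx$. Since $|\zeta|\le2M$, we obtain for $V_\theta=V(x,\nabla u_\theta)$
\[
 \|V_\theta-V_{\theta'}\|_{L^2(B)}^2\lesssim I\le c\,|\theta-\theta'|^p .
\]
Let $\Delta_n^2$ be the sum of $|V_\theta-V_{\theta'}|^2$ over the $2^n$ pairs of neighbours in $\Theta_n$. Then $\|\Delta_n\|_{L^2(B)}\le c\,2^{n(1-p)/2}$. Every point of $\Theta_n\setminus\Theta_{n-1}$ has a neighbour in $\Theta_{n-1}$. As $p>1$, this gives
\[
 \sup_{\theta\in\Theta}|V_\theta|\le|V_0|+\sum_{n\ge1}\Delta_n\in L^2(B).
\]
It remains to note that $\Phi(x,|\nabla u_\theta|)\le|V_\theta|^2$.
\end{proof}

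\begin{corollary}\label{cor:dom}
We have $h\in X(\{u_\theta:\theta\in\Theta\})$ and $|\nabla h|\le\Gamma$ almost everywhere in $\Omega$.
\end{corollary}

\begin{proof}
On $\Omega\setminus Z$ consider the pseudometric $d_n(x,y)=\max_{\theta\in\Theta_n}|u_\theta(x)-u_\theta(y)|$. By Proposition~\ref{prop:dom} and \eqref{eq:lip} we have $|h(x)-h(y)|\le d_n(x,y)+\varepsilon_n$ with $\varepsilon_n=c\,2^{-n}$. The functions $u_\theta$ are bounded on $\Omega$, so there is a finite $\varepsilon_n$-net $\{y_j\}$ for $d_n$. Put
\[
 h_n(x)=\min_j\big(h(y_j)+d_n(x,y_j)\big).
\]
Then $|h_n-h|\le3\varepsilon_n$. The function $h_n$ is built from finitely many functions $\pm u_\theta+\mathrm{const}$ by maxima and minima. So it lies in the required space, and $|\nabla h_n|\le\Gamma$. We conclude by Lemma~\ref{lem:max} and Lemma~\ref{lem:basic}(i).
\end{proof}

Now we pass from minimizers to arbitrary functions. Let $\mathcal B$ and $X$ be as in Theorem~\ref{thm:density}. We call a bounded function $u\in W$ \emph{tame} on an open set $O\subset\Omega$ if $\eta u\in X$ for all $\eta\in C_0^\infty(O)$ and $u$ is continuous at $\Hone$-almost every point of $O$. By partition of unity this property is local.

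\begin{lemma}[On balayage]\label{lem:bal}
Let $u$ be tame on $O$ and let $z\in\Omega$. For almost every $r$ with $B=B_r(z)\in\mathcal B$, the function $h=T_Bu$ is tame on $O\cup B$.
\end{lemma}

\begin{proof}
For almost every $r$ the trace $f$ of $u$ on $\partial B$ is continuous, and at every point of $O\cap\partial B$ the function $u$ is continuous and equal to $f$. Fix such $r$ and take $g_n\in C_0^\infty(\R^2)$ with $|g_n-f|<1/n$ on $\partial B$. By Lemma~\ref{lem:cont} and Corollary~\ref{cor:dom} the functions $h_n=T_Bg_n$ are tame on $\Omega$. By \eqref{eq:comp} we have $|h_n-h|\le1/n$ in $B$.

First we show that $h$ is tame on $B$. Let $\eta\in C_0^\infty(B)$, $0\le\eta\le1$, and put $t=|\nabla h_n|$, $s=2q|h_n||\nabla\eta|$. Testing \eqref{eq:EL} with $\eta^qh_n$ gives
\[
 2\int_B\eta^q\,\Phi'(x,t)\,t\,dx\le\int_B\eta^{q-1}\Phi'(x,t)\,s\,dx\le\int_B\eta^q\,\Phi'(x,t)\,t\,dx+\int_B\Phi'(x,s)\,s\,dx .
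\]
In the last step we distinguished the cases $s\le\eta t$ and $s>\eta t$ and used \eqref{eq:elem}. Thus the energies of $h_n$ are bounded on compact subsets of $B$. Lemma~\ref{lem:basic}(i) and the uniform convergence show that $h$ is tame on $B$.

Next we show that $h$ is tame on $O$. Let $S_n(\tau)=\operatorname{sgn}(\tau)(|\tau|-1/n)_+$ and
\[
 k_n=\one_B\,S_n(h_n-u)\in W_0(B),\qquad E_n=\{k_n\ne0\}.
\]
Then $k_n\to h-u$ uniformly and $\nabla k_n=\one_{E_n}(\nabla h_n-\nabla u)$. Testing the equation for $h_n$ with $k_n$ and using convexity, we get
\[
 \int_{E_n}\Phi(x,|\nabla h_n|)\,dx\le\int_{E_n}\Phi(x,|\nabla u|)\,dx .
\]
Hence $\F(k_n)\le c\,\F(u)$.

Each point of $O\cap\partial B$ has a neighbourhood in which $|u-g_n|<1/n$. In this neighbourhood $k_n=S_n(h_n-u)$ and $|h-h_n|\le1/n$ on both sides of $\partial B$. So near any point of $O$ the function $k_n$ coincides either with $0$ or with $S_n(h_n-u)$. By Lemma~\ref{lem:basic}(ii) we have $\eta k_n\in X$ for $\eta\in C_0^\infty(O)$, and Lemma~\ref{lem:basic}(i) gives $\eta h\in X$. Finally, $h$ is continuous at those points of $O\cap\partial B$ at which all $h_n$ are continuous, and $h=u$ outside $B$.
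\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By truncation we may assume that $u$ is bounded. Let $K$ be its support. Then $u$ is tame on $\Omega\setminus K$.

For small $\rho>0$ consider the points of $\rho\Z^2$ within distance $\rho$ of $K$, and divide them into sixteen classes modulo $4\rho\Z^2$. We go through these points class by class. At each point we apply to the current function the operator $T_B$, where $B\in\mathcal B$ is centred at this point and its radius is chosen in $(\rho,2\rho)$ according to Lemma~\ref{lem:bal}. The discs cover $K$. So the final function $u_\rho$ is tame on $\Omega$. It has compact support, whence $u_\rho\in X$. No step increases the energy, so $\F(u_\rho)\le\F(u)$.

Discs of one class are disjoint. Let $u'$ and $u''$ be the functions before and after the treatment of a class. The Poincar\'e inequality in $W_0^{1,1}(B)$ and Young's inequality give
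\[
 \|u'-u''\|_{L^1}\le c\rho\int_\Omega(|\nabla u'|+|\nabla u''|)\,dx\le c\rho\Big(\F(u)+\int_\Omega\Phi^*(x,1)\,dx\Big).
\]
Thus $u_\rho\to u$ in $L^1$ as $\rho\to0$, and $u\in X$ by Lemma~\ref{lem:basic}(i).
\end{proof}

Together with Lemma~\ref{lem:basic}, Theorem~\ref{thm:density} yields the following.

\begin{corollary}\label{cor:test}
If $u_{B,\xi}\in H$ for all $\xi$ and all $B$ from an ample family, then $\Phi$ is regular.
\end{corollary}

It remains to relate the functions $u_{B,\xi}$ to crosses. We cut them into thin slices, as in Maz'ya's truncation method.

\begin{lemma}\label{lem:cross}
Suppose that the cost of every cross is at least $\kappa>0$. Then $u_{B,\xi}\in H$ whenever $5B\Subset\Omega$.
\end{lemma}

\begin{proof}
We may assume that $B=B_r(0)$ and $\xi=(M,0)$ with $M>0$. Write $u=u_{B,\xi}$ and $S=(-2r,2r)^2$, so that $|u|\le2Mr$ in $S$. Let $Y$ be the closure of Lipschitz functions in $W^{1,\Phi(\cdot)}(S)$. For an interval $[c,c+\delta]\subset[-2Mr,2Mr]$ put
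\[
 O^-=\{u^*<c\},\qquad O^+=\{u_*>c+\delta\},\qquad\bar u_c=\min\{(u-c)_+,\delta\}.
\]
We claim that there is $h_c\in Y$ with $0\le h_c\le\delta$ such that
\begin{equation}\label{eq:slice}
 h_c=0\text{ in }S\cap O^-,\qquad h_c=\delta\text{ in }S\cap O^+,\qquad\int_S\Phi(x,|\nabla h_c|)\,dx\le C(\kappa,q)\,\F(\bar u_c).
\end{equation}
By compactness and Lemma~\ref{lem:basic}(i), it is enough to prove this with $O^\pm$ replaced by arbitrary compact subsets $K^\pm\subset O^\pm$.

\emph{Step 1: the quadrilateral.} By Lemma~\ref{lem:conn} with $g=0$ the set $O^+$ is connected. So we may assume that $K^+$ is connected and contains the point $(3r,0)$. Outside $\overline B$ the set $O^+$ coincides with $\{Mx_1>c+\delta\}$. Let $a$ be slightly larger than $(c+\delta)/M$. There is a smooth function on $\R^2$ which is positive on $K^+$, negative outside $O^+$, and equal to $x_1-a$ outside $\frac32B$. By Sard's theorem we can arrange that zero is a regular value. Its zero set has exactly one unbounded component. This is a smooth curve $\gamma^+\subset O^+$, straight and vertical outside $\frac32B$, and $K^+$ lies to the right of it. In the same way we find $\gamma^-\subset O^-$ with $K^-$ to the left of it.

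The two curves are disjoint and bound a simply connected strip $\Sigma\subset\{|x_1|<3r\}$. We set
\[
 Q_0=\Sigma\cap\{|x_2|<2r\},\qquad Q=\Sigma\cap\{|x_2|<3r\}.
\]

\emph{Step 2: the cross.} Let $h$ minimize $\int_{Q_0}\Phi(x,|\nabla h|)\,dx$ over the closure in $W^{1,\Phi(\cdot)}(Q_0)$ of the Lipschitz functions which equal $0$ on $\gamma^-$ and $\delta$ on $\gamma^+$. By truncation $0\le h\le\delta$. By the Euler--Lagrange equation the field $b=\one_{Q_0}A(x,\nabla h)$ is solenoidal in $\Sigma$. Hence $b=\pm\nabla^\perp v$, where $v\in W^{1,\Phi^*(\cdot)}(Q)$ equals $0$ for $x_2<-2r$ and a constant $t\ge0$ for $x_2>2r$. If $\zeta$ is a smooth admissible function, the same equation and Stokes' formula give
\[
 \int_{Q_0}\big(\Phi(x,|\nabla h|)+\Phi^*(x,|b|)\big)\,dx=\int_{Q_0}b\cdot\nabla h\,dx=\int_{Q_0}b\cdot\nabla\zeta\,dx=\delta t .
\]
In particular $t>0$. For $0<\lambda\le1$ the triple $(Q,\bar u_c,\lambda v)$ is a cross. By the assumption and \eqref{eq:elem},
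\[
 \kappa\lambda\,\delta t\le\F(\bar u_c)+\lambda^{q'}\delta t .
\]
Choosing $\lambda$ with $\lambda^{q'-1}\le\kappa/2$, we get
\[
 \int_{Q_0}\Phi(x,|\nabla h|)\,dx\le\delta t\le\frac2{\kappa\lambda}\,\F(\bar u_c).
\]
We extend $h$ by $0$ to the left and by $\delta$ to the right and restrict it to $S$. This proves \eqref{eq:slice}.

\emph{Step 3: summation.} Divide $[-2Mr,2Mr]$ into equal intervals $[c,c+\delta]$ and let $f_\delta=-2Mr+\sum_ch_c\in Y$. By Lemma~\ref{lem:cont} we have $u_*=u=u^*$ almost everywhere. So $h_c=\bar u_c$ and $\nabla h_c=0$ almost everywhere outside $\{c\le u\le c+\delta\}$. Each point lies in at most two of these sets. Therefore $|f_\delta-u|\le2\delta$ in $S$ and
\[
 \int_S\Phi(x,|\nabla f_\delta|)\,dx\le C\sum_c\F(\bar u_c)\le C\,\F(u).
\]
Letting $\delta\to0$ we find $u\in Y$. The bounded function $u-\xi\cdot x$ has compact support in $S$. Truncating its Lipschitz approximations and multiplying them by a cut-off function, we obtain $u\in H$.
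\end{proof}

We can now prove the criterion.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a)$\Rightarrow$(b). Let $(Q,u,v)$ be a cross. We may assume that $0\le u\le s$. Take a smooth function $\zeta$ equal to $0$ near $I_1$ and to $s$ near $I_3$. Near each point of $\partial Q$ either $u-\zeta$ or $\nabla v$ vanishes. So for a suitable $\eta\in C_0^\infty(Q)$,
\[
 \int_Q\nabla(u-\zeta)\cdot\nabla^\perp v\,dx=\int_Q\nabla\big(\eta(u-\zeta)\big)\cdot\nabla^\perp v\,dx .
\]
The last integral is zero, since $\eta(u-\zeta)$ is a limit of functions from $C_0^\infty(Q)$. Hence
\[
 \Big|\int_Q\nabla u\cdot\nabla^\perp v\,dx\Big|=\Big|\int_{\partial Q}v\,d\zeta\Big|=st,
\]
and (b) follows from Young's inequality.

(b)$\Rightarrow$(c) is obvious.

(c)$\Rightarrow$(a). Neither statement changes if $\Phi$ is replaced by an equivalent integrand, so we may assume \eqref{eq:pq}. Each point of $\Omega$ has a neighbourhood in which the costs of crosses are bounded away from zero. By Lemma~\ref{lem:cross} and Corollary~\ref{cor:test}, $\Phi$ is regular in this neighbourhood. We conclude by Lemma~\ref{lem:basic}(iii).

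(a)$\Rightarrow$(d). Fix $z$ and $\xi$, and put $m_i(r)=\E_i(B_r(z),\xi)-\int_{B_r(z)}\Phi(x,|\xi|)\,dx$. By Lemma~\ref{lem:basic}(iii) we have $m_2(r')\le m_1(r)\le m_2(r)$ for $r<r'$. So $m_1=m_2$ at all points of continuity of the monotone function $m_2$. Thus, for all but countably many $r$, the equality $\E_1=\E_2$ holds for all rational $\xi$. It then holds for all $\xi$, because $\E_1$ and $\E_2$ are finite and convex in $\xi$.

(d)$\Rightarrow$(a). If $\E_1(B,\xi)=\E_2(B,\xi)$, then a smooth minimizing sequence has a subsequence converging in $L^1$ to the unique minimizer $u_{B,\xi}$. So $u_{B,\xi}\in H$ by Lemma~\ref{lem:basic}(i), and Corollary~\ref{cor:test} applies.
\end{proof}

\begin{remark}\label{rem:dual}
Condition (d) can be written in terms of smooth functions only:
\[
 \E_2(B,\xi)-\E_1(B,\xi)=\inf_{\varphi\in C_0^\infty(B),\ v\in C^\infty(\R^2)}\int_B\big(\Phi(x,|\xi+\nabla\varphi|)+\Phi^*(x,|\nabla v|)-\xi\cdot\nabla^\perp v\big)\,dx .
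\]
Indeed, by Young's inequality $\E_1\ge\int_B(\xi\cdot b-\Phi^*(x,|b|))\,dx$ for $b=\nabla^\perp v$, and equality holds for the flux $b=A(x,\nabla u_{B,\xi})$. A field in $L^{\Phi(\cdot)}(B)$ which annihilates all $\nabla^\perp v$ is curl-free after extension by zero. So it is the gradient of a function in $W_0(B)$, and it annihilates the flux. By the Hahn--Banach theorem the flux is a limit of fields $\nabla^\perp v$ in $L^{\Phi^*(\cdot)}(B)$.
\end{remark}

\section{Weighted Dirichlet energy}

For quadratic integrands the family of tests in Theorem~\ref{thm:main}(d) can be replaced by a single one. Let $\T=\R^2/\Z^2$ and $\Phi(x,t)=w(x)t^2$, where $w>0$ and $w,1/w\in L^1(\T)$. The spaces $W$ and $H$ are now taken on $\T$. Parts (i) and (ii) of Lemma~\ref{lem:basic} remain valid, with $G$ periodic in $x$. The two homogenized matrices are the symmetric matrices defined by
\[
 \bA_W(w)\xi\cdot\xi=\min_{\varphi\in W}\int_\T w|\xi+\nabla\varphi|^2dx,\qquad
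 \bA_H(w)\xi\cdot\xi=\inf_{\varphi\in C^\infty(\T)}\int_\T w|\xi+\nabla\varphi|^2dx .
\]
They satisfy $(\int_\T1/w)^{-1}\le\bA_W\le\bA_H\le\int_\T w$. Let $\varphi_1,\varphi_2\in W$ be the minimizers with zero mean for the two coordinate vectors $\xi$. The \emph{harmonic coordinates} are
\[
 U(x)=x+(\varphi_1(x),\varphi_2(x)).
\]
Since $U(x+k)=U(x)+k$ for $k\in\Z^2$, the composition $g\circ U$ is periodic if $g$ is.

\begin{theorem}[Periodic weights]\label{thm:weight}
The functions $g\circ U$ with $g\in C^\infty(\T)$ are dense in $W$. Moreover,
\[
 H=W\quad\Longleftrightarrow\quad\bA_H(w)=\bA_W(w)\quad\Longleftrightarrow\quad\det\bA_H(w)\,\det\bA_H(1/w)=1 .
\]
\end{theorem}

We begin with two lemmata on smooth weights, with estimates which do not depend on the ellipticity constants. The univalence of $U$ is due to Alessandrini and Nesi~\cite{AN}. The gain of regularity in harmonic coordinates was used for uniformly elliptic equations by Owhadi and Zhang~\cite{OZ}.

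\begin{lemma}\label{lem:inverse}
Let $w$ be smooth and positive, and let $\int_\T(w+1/w)\,dx\le K$. Then $U$ is a diffeomorphism of $\R^2$, and with $\rho_0=1/(2K(1+K))$ there holds
\[
 |x-y|^2\log\frac{\rho_0}{|U(x)-U(y)|}\le2\pi K\qquad\text{for }x\ne y .
\]
\end{lemma}

\begin{proof}
For a unit vector $\xi$ let $u=\xi\cdot U$. Define $v$ by $\nabla^\perp v=w\nabla u$ and $v(0)=0$, so that $v$ depends linearly on $\xi$. The map $f=(u,v)$ is quasiregular, with $\det\nabla f=w|\nabla u|^2$. It differs by a periodic map from a linear map $\Lambda$ with $|\Lambda|\le1+K$ and $\det\Lambda=\bA_W\xi\cdot\xi\ge1/K$. So $f$ is proper and has degree one. By the Sto\"\i low factorization~\cite{AIM} it is a homeomorphism of $\R^2$.

By the Hartman--Wintner theorem~\cite{HW}, near a critical point $\nabla u$ would be asymptotic to the gradient of a homogeneous harmonic polynomial of degree $k\ge2$. Then $f$ would have local degree $k$. Hence $\nabla(\xi\cdot U)\neq0$ for all unit $\xi$. Thus $U$ is a proper local diffeomorphism of $\R^2$, and therefore a diffeomorphism.

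Given $x\neq y$, choose $\xi$ so that $v(x)=v(y)$. Then $|f(x)-f(y)|\le\delta:=|U(x)-U(y)|$, and we may assume that $\delta<\rho_0$. Let $D_\rho=B_\rho(f(x))$. Since $|\Lambda k|\ge2\rho_0$ for $k\in\Z^2\setminus\{0\}$, no two points of $f^{-1}(D_{\rho_0})$ differ by an integer vector. Changing variables, we get for the Hilbert--Schmidt norm
\[
 \int_{D_{\rho_0}}|\nabla f^{-1}|^2=\int_{f^{-1}(D_{\rho_0})}\Big(w+\frac1w\Big)dx\le K .
\]
For $\delta<\rho<\rho_0$ the curve $f^{-1}(\partial D_\rho)$ encloses $x$ and $y$, so its length is at least $|x-y|$. Hence $|x-y|^2\le2\pi\rho\int_{\partial D_\rho}|\nabla f^{-1}|^2\,d\Hone$. We divide by $\rho$ and integrate.
\end{proof}

\begin{lemma}\label{lem:obst}
Let $w$ be smooth and positive. Let $G^-<G^+$ be smooth functions on $\T$ with $|\nabla G^\pm|\le L$, and let $h$ minimize $\int_\T w|\nabla h|^2dx$ under the constraint $G^-\circ U\le h\le G^+\circ U$. Then $h=g\circ U$ with $|\nabla g|\le L$.
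\end{lemma}

\begin{proof}
Solutions of double obstacle problems with smooth data are of class $C^1$, see~\cite[Chapter~4]{Tro}. So $g=h\circ U^{-1}\in C^1(\T)$, and $|\nabla g|\le L$ at the points where $g$ touches $G^-$ or $G^+$. On the remaining open set $g$ is smooth. Since $h$ and the components of $U$ solve the same equation there, we have
\[
 \sum_{i,j}a_{ij}\partial_i\partial_jg=0,\qquad a_{ij}=(\nabla U_i\cdot\nabla U_j)\circ U^{-1},
\]
with a positive definite matrix $(a_{ij})$. As in~\cite[Chapter~12]{GT}, the derivatives of $g$ then obey the maximum principle. Indeed, dividing by $a_{22}$ and differentiating, we find for $k=\partial_1g$ the elliptic equation
\[
 \partial_1\Big(\frac{a_{11}}{a_{22}}\partial_1k+\frac{2a_{12}}{a_{22}}\partial_2k\Big)+\partial_2^2k=0 .
\]
If $\max_\T k>L$, then by the strong maximum principle the set where this maximum is attained is both open and closed in $\T$. This is impossible, because $k$ has zero mean. After a rotation of coordinates the same argument applies to every directional derivative.
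\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
We approximate $w$ by smooth weights in such a way that the limit problem is posed in $W$, cf.~\cite{ZP}. Let $\omega_n$ be standard mollifiers and define $w_n$ by $1/w_n=\omega_n*(1/w)$. By the Cauchy--Schwarz inequality $w_n|\omega_n*f|^2\le\omega_n*(w|f|^2)$, so
\begin{equation}\label{eq:up}
 \int_\T w_n|\omega_n*f|^2dx\le\int_\T w|f|^2dx .
\end{equation}
In particular $\int_\T(w_n+1/w_n)\,dx\le\int_\T(w+1/w)\,dx$. Since $1/w_n\to1/w$ in $L^1$, any sequence $f_n$ with bounded $\int_\T w_n|f_n|^2dx$ is equi-integrable. If it converges to $f$ weakly in $L^1$, then
\begin{equation}\label{eq:low}
 \int_\T w|f|^2dx=\sup_{b\in L^\infty}\int_\T\Big(2b\cdot f-\frac{|b|^2}w\Big)dx\le\liminf_{n\to\infty}\int_\T w_n|f_n|^2dx .
\end{equation}
By \eqref{eq:up}, \eqref{eq:low} and the uniqueness of minimizers, the harmonic coordinates $U_n$ of $w_n$ converge to $U$ in $L^1_{\mathrm{loc}}$. By Lemma~\ref{lem:inverse} the maps $U_n^{-1}$ have a common modulus of continuity.

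Let $Y$ be the closure of $\{g\circ U:g\in C^\infty(\T)\}$ in $W$. By Lemma~\ref{lem:basic}(i) it contains $g\circ U$ for all Lipschitz $g$. To prove $Y=W$ it suffices to show that $Y$ contains every bounded $u\in W$ which is continuous almost everywhere. This follows by truncation, partition of unity and Lemma~\ref{lem:basic}(i), since the functions $u_\rho$ in the proof of Theorem~\ref{thm:density} are of this kind.

Fix such $u$ and $\varepsilon>0$. As $u_*=u^*$ almost everywhere, there are continuous functions $\psi^-\le u\le\psi^+$ with $\int_\T(\psi^+-\psi^-)\,dx<\varepsilon$. The periodic functions $\psi^\pm\circ U_n^{-1}$ are equicontinuous. Mollifying them at a fixed small scale and adding $\pm2\varepsilon$, we obtain $G_n^\pm\in C^\infty(\T)$ with
\[
 \varepsilon\le\pm(G_n^\pm\circ U_n-\psi^\pm)\le3\varepsilon,\qquad|\nabla G_n^\pm|\le L,
\]
where $L$ does not depend on $n$. Let $g_n\circ U_n$ be the minimizer from Lemma~\ref{lem:obst} for the weight $w_n$ and these obstacles. For large $n$ the function $\omega_n*u$ is admissible. So by \eqref{eq:up},
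\[
 \int_\T w_n|\nabla(g_n\circ U_n)|^2dx\le\int_\T w|\nabla u|^2dx .
\]
A subsequence of the $L$-Lipschitz functions $g_n$ converges uniformly to some $g$, and then $g_n\circ U_n\to g\circ U$ in $L^1$. By \eqref{eq:low} we have $\F(g\circ U)\le\F(u)$, and by the choice of the obstacles $\|g\circ U-u\|_{L^1}\le4\varepsilon$. Letting $\varepsilon\to0$ and using Lemma~\ref{lem:basic}(i), we get $u\in Y$. The density is proved.

Clearly $H=W$ implies $\bA_H=\bA_W$. Conversely, if $\bA_H=\bA_W$, then $\varphi_1,\varphi_2$ are limits of smooth minimizing sequences and belong to $H$. So $W=Y\subset H$.

Finally we argue as in Remark~\ref{rem:dual}. A field in $L^2(w)$ which annihilates all fields $\eta+\nabla^\perp v$ with $\eta\in\R^2$, $v\in C^\infty(\T)$ is the gradient of a function in $W$. So the flux $w\nabla(\xi\cdot U)$ is a limit of such fields in $L^2(1/w)$, and
\[
 \bA_W(w)\xi\cdot\xi=\sup_{\eta,v}\Big(2\xi\cdot\eta-\int_\T\frac{|\eta+\nabla^\perp v|^2}w\,dx\Big).
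\]
This means that $\bA_W(w)^{-1}=R^T\bA_H(1/w)R$, where $R$ is the rotation by a right angle. Hence
\[
 \det\bA_H(w)\,\det\bA_H(1/w)=\frac{\det\bA_H(w)}{\det\bA_W(w)} .
\]
Since $0<\bA_W\le\bA_H$, this number equals one if and only if $\bA_H=\bA_W$.
\end{proof}

We close with an example showing that the restriction on the dimension cannot be dropped.

\begin{example}\label{ex}
Write $x=(x',x'')\in\R^2\times\R^2$, and let $\Sigma_1=\{|x'|>2|x''|\}$ and $\Sigma_2=\{|x''|>2|x'|\}$ be subsets of the unit sphere $S^3$. Both are connected and symmetric under $x\mapsto-x$. On $\R^4/\Z^4$ put $w=|x|^{-3}$ if $|x|<\frac14$ and $x/|x|\in\Sigma_1\cup\Sigma_2$, and $w=1$ elsewhere. Then $w,1/w\in L^1$.

For odd $u\in W$ the Poincar\'e inequalities on $\Sigma_1$, $\Sigma_2$ and $S^3$ give $\int_{|x|<1/4}w\,u^2|x|^{-2}dx<\infty$. So $u$ can be cut off near the origin, and $u\in H$. Since $w$ is even, the minimizers $\varphi_j$ are odd. Hence $\bA_H=\bA_W$, and all functions $g\circ U$ belong to $H$.

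On the other hand, let $m_i(r)$ be the mean value of $u\in W$ over $r\Sigma_i$. Then $\int_0^{1/4}|m_i'|^2dr\le c\int w|\nabla u|^2dx$. So $u\mapsto m_1(0)-m_2(0)$ is a bounded functional on $W$ which vanishes on $H$. Take $\theta\in C^\infty(S^3)$ equal to $1$ on $\Sigma_1$ and to $0$ on $\Sigma_2$, and multiply $\theta(x/|x|)$ by a cut-off function equal to one near the origin. The product belongs to $W$, and the functional takes the value one on it. Thus $H\ne W$.
\end{example}

\end{document}
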